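\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[inline]{enumitem}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{parts}{\begin{enumerate}[leftmargin=20pt,label=(\alph*)]}{\end{enumerate}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ham}{\mathsf{H}}
\newcommand{\Heff}{\overline{\mathsf{H}}}
\newcommand{\Lag}{\mathsf{L}}
\newcommand{\pp}{\mathcal{L}}
\newcommand{\en}{\mathsf{e}}
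\newcommand{\fil}{\mathcal{F}}
\newcommand{\bump}{\mathcal{B}}
\newcommand{\act}{\mathcal{W}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfj}{\mathsf{j}}
\newcommand{\sfu}{\mathsf{u}}
\newcommand{\sfm}{\mathsf{m}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Var}{Var}

\title{Power-law fluctuations for convex KPZ equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Wolf's conjecture predicts that a randomly growing two-dimensional surface has power-law fluctuations whenever its growth speed has a definite Hessian.
We prove a power-law lower bound for the Kardar--Parisi--Zhang equation with a general uniformly convex nonlinearity and spatially mollified noise.
The bound holds at every noise strength and almost every slope.
For every definite quadratic nonlinearity it holds at every slope, with an absolute exponent.
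The proof uses neither the Cole--Hopf transformation nor Galilean invariance of the equation.
Its key step shows that the noise before or after a given time reveals a positive fraction of the entropy of the characteristic at that time.
\end{abstract}

\maketitle

\section{Introduction}
\label{s.intro}

Two is the critical dimension of the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}
\begin{align}
	\label{e.kpz}
	\partial_t h = \tfrac12\Delta h + \Ham(\nabla h) + \beta\,\xi\ ,
	\qquad h(0,x)=p\cdot x\ , \quad x\in\R^2\ .
\end{align}
Here $\beta>0$, and $\xi$ is the spacetime white noise convolved in space with a smooth, compactly supported probability density $\varphi$.
When $\Ham(p)=|p|^2/2$, the function $e^h$ solves the mollified stochastic heat equation.
As $\beta\to0$, on time scales of order $\exp(4\pi/\beta^2)$, that equation is described by the Stochastic Heat Flow (SHF), which was constructed in \cite{CSZ} and characterized axiomatically in \cite{Tsai}.
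The SHF captures the onset of the nonlinear behavior.
It leaves open what happens at later times, and what happens for other nonlinearities, for which there is no linear equation and no moment formula.

The expected answer goes back to \cite{KPZ,Wolf} and is known as Wolf's conjecture; see \cite[Section~2]{Ton}.
If the Hessian of the growth speed has positive determinant, the height should fluctuate like a positive power of time, however weak the noise is.
Simulations put the exponent near $0.24$.
If the determinant is nonpositive, the exponent should vanish.

In this paper, we prove a power-law lower bound on the first side of this dichotomy, for the class of uniformly convex nonlinearities.

To state the result, assume that
\begin{align}
	\label{e.convex}
	\Ham\in C^\infty(\R^2)\ , \qquad \mathsf{a} I\leq D^2\Ham\leq \mathsf{a}' I \quad\text{for some } 0<\mathsf{a}\leq\mathsf{a}'<\infty\ .
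\end{align}
The concave case reduces to this one through $h\mapsto-h$.
We take $h$ to be the solution given by the stochastic control formula \eqref{e.S}, which is the limit of the classical solutions on growing tori.
The growth speed
$
	\Heff(p):=\lim_{t\to\infty}t^{-1}\E\, h(t,0)
$
exists by superadditivity and is a finite convex function of the slope $p$.

\begin{defn}
Call $p$ a \textbf{regular slope} if $\Heff(p+q)\leq\Heff(p)+v\cdot q+O(|q|^2)$ as $q\to0$, for some $v\in\R^2$.
\end{defn}
\noindent
By Alexandrov's theorem, almost every slope is regular.

\begin{thm}\label{t.main}
Assume \eqref{e.convex}, take any $\beta>0$, and take any regular slope $p$.
There exist $\kappa>0$ and $T_0<\infty$ such that, for all $t\geq T_0$,
\begin{align}
	\label{e.main}
	\inf_{y\in\R}\ \P\big[\,|h(t,0)-y|\geq t^{\kappa}\,\big]\geq\kappa\ .
\end{align}
In particular, $\Var h(t,0)\geq\kappa\, t^{2\kappa}$.
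\end{thm}

For the equation that Wolf considered, no slope is excluded and the exponent is uniform.

\begin{thm}\label{t.wolf}
There exists an absolute constant $\kappa>0$ with the following property.
Let $\Ham(q)=\frac12 q\cdot Qq$, where $Q$ is symmetric and $\det Q>0$.
Then, for every $\beta>0$, $\varphi$, and $p$, the bound \eqref{e.main} holds for all large enough $t$.
\end{thm}

In the scaling used for the SHF, Theorem~\ref{t.wolf} says that, when the noise is mollified on scale $\e$ and $\beta$ is held fixed, the height at a fixed positive time fluctuates on a scale of at least $\e^{-2\kappa}$.

Let us also state what is not proven.
Our $\kappa$ is very small, and we do not show that the growth exponent exists or is independent of the model.
We do not treat the spatial roughness of stationary states, or the slopes that are not regular.

\subsection{Information, bumps, proof ideas}
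\label{s.intro.pf}
The height $F=h(T,0)$ is the value of a control problem, whose optimal trajectory $X$ we call the characteristic.
By the Clark--Ocone formula, $\Var F$ is at least of order $\int_0^T\d s\, e^{-\mathsf{Ent}_s}$, where $\mathsf{Ent}_s$ is the entropy of the unit cell containing $X_s$ given the noise on \emph{one side} of time $s$.
If the fluctuations are $T^{o(1)}$, then $X_s$ spreads over an area $T^{1+o(1)}$.
Discarding the conditioning then gives only $\Var F\geq T^{-o(1)}$, which is how criticality shows up.
It therefore suffices to prove that the noise on one side carries $c\log T$ units of information about $X_s$.

We collect this information from windows of time scales $[\theta,K\theta]$ over which the size $\sigma$ of the fluctuations stays within a bounded factor.
Two observations are used.
First, the most recent increase of $\sigma$ must have had a cause.
We show that it forces the existence of \emph{bumps}, namely time slabs across which one gains a large multiple of $\sigma$, and we bound their probability from below (Proposition~\ref{p.bump}).
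A long window contains bumps, so the optimal value exceeds by a multiple of $\sigma$ the value obtained by joining two typical half-paths.
Hence at least one half of the characteristic is atypically good.
Second, since $\sigma$ hardly grows across the window, upward deviations of size $C\sigma$ are polynomially unlikely in $K$ (Lemma~\ref{l.select}).
Ehrhard's inequality extends this to deviations of size $c\sigma$.
Thus, with probability bounded away from zero, $X_s$ lies in one of two sets of density $K^{-c}$, each determined by the noise on one side.
Summing over the windows gives the required information.

This argument treats the evolution as if it commuted with taking maxima, which uniform convexity justifies up to errors of order $\log T$; see \eqref{e.key}.
We hence need a separate argument to show that $\sigma$ outgrows $\log T$ at any noise strength.
This is Proposition~\ref{p.weak}, whose proof again uses the dimension.

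\subsection{Some related literature}
\label{s.intro.lite}
Lower bounds on the variance in terms of the spread of the optimal path go back to \cite{WA,NP}.
They correspond to discarding the conditioning above.
For two-dimensional directed polymers, the free energy at weak noise is studied in \cite{Lac,BN}.
The logarithm of the SHF is constructed in \cite{BCC+}, and its universality among non-quadratic growth equations is studied in \cite{NQ}.
Those two works concern the critical window.
On the other side of Wolf's dichotomy, see \cite{Ton} for solvable models and \cite{CET} for the equation with a traceless Hessian.

A heuristic that explains the conjecture by the spreading of positive bumps is due to Pr\"ahofer; see \cite[Section~2.1]{Ton}.
The consequence of Ehrhard's inequality \cite{Ehr} that we rely on was exploited in \cite{PV}.
A related convexity property \cite{Chen} has been applied to the SHF in \cite{LX,BCC+}.
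Comparing different velocities by shearing the noise is the method of \cite{BD}.
The idea of controlling the error in the mean by random fluctuations, which underlies Lemma~\ref{l.growth}, comes from \cite{Alex}.

\subsection*{Outline}
Section~\ref{s.tools} sets up the control problem and the Gaussian tools.
Section~\ref{s.scale} defines the scales of fluctuations and constructs bumps.
Section~\ref{s.main} proves the theorems given Proposition~\ref{p.weak}, which is proven in Section~\ref{s.weak}.
The appendix contains the proofs of some crude estimates.

\section{Notation and tools}
\label{s.tools}

\subsection{Normalization}
\label{s.tools.norm}
Replacing $\Ham(q)$ with $\Ham(p+q)-v\cdot q$ amounts to subtracting $p\cdot x$ from $h$ and passing to a moving frame.
Since the noise is white in time and stationary in space, this does not change the law of $h(t,0)$.
We next multiply $h$ by $\mathsf a$ and absorb all constant factors in the noise into $\varphi$.
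Because $\Heff$ grows at most quadratically (see \eqref{e.quadgrowth}), it then suffices to consider
\begin{align}
\label{e.normal}
\begin{gathered}
	\partial_t h=\tfrac12\nabla\cdot\nu\nabla h+\Ham(\nabla h)+\xi\ ,\qquad h(0,\cdot)=0\ ,
\\
	0<\nu\leq I\leq D^2\Ham\leq\Gamma I\ ,
	\qquad
	\Heff(q)\leq\Heff(0)+\Gamma|q|^2\ \text{ for all }q\ ,
\end{gathered}
\end{align}
where $\nu$ is a constant matrix and $\Gamma\geq1$.
We will prove \eqref{e.main} for \eqref{e.normal} with a $\kappa$ that \emph{depends only on $\Gamma$}.
This also gives Theorem~\ref{t.wolf}.
Indeed, we may assume $Q>0$ there.
A linear change of $x$ and a rescaling of $h$ then give $\Ham(q)=|q|^2/2$ and $\nu\leq I$.
In that case, shearing the noise shows that $\Heff(q)=\Heff(0)+|q|^2/2$, so every slope is regular and we can take $\Gamma=1$.

Hereafter $T$ is large, and $o(1)$ refers to $T\to\infty$.
Positive constants denoted by $c,C$ depend only on $\Gamma$.
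Those denoted by $c_*,C_*$ may depend on the whole equation, but not on $T$.
We write $x^\pm$ for the positive and negative parts of a real number $x$.

\subsection{The control problem and its characteristics}
Let $W(r,x):=\int_0^r\d r'\,\xi(r',x)$, and let $\fil_{s,t}$ be the sigma algebra generated by the noise on $[s,t]$.
We run time in the direction of the control problem, which is opposite to that of \eqref{e.normal}.
Let $B$ be an auxiliary Brownian motion.
We write $\PP,\EE$ when the noise is held fixed, and $\P,\E$ when everything is averaged.
For a $B$-progressive control $u$ with $\EE\int|u|^2<\infty$, set $X_r=x+\int_s^r u+\sqrt\nu(B_r-B_s)$ and
\begin{align*}
	\act_{s,t}:=W(t,X_t)-W(s,X_s)-\int_s^t\d r\,\big(u_r\cdot\nabla W+\tfrac12\nabla\cdot\nu\nabla W\big)(r,X_r)\ .
\end{align*}
By It\^o's formula, $\EE\,\act_{s,t}$ gives a meaning to $\EE\int_s^t\d r\,\xi(r,X_r)$.
Let $\Lag$ be the Legendre transform of $\Ham$, so that $\Gamma^{-1}I\leq D^2\Lag\leq I$, and define
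\begin{align}
	\label{e.S}
	S_{s,t}f(x):=\sup_u\ \EE\Big[f(X_t)+\act_{s,t}-\int_s^t\d r\,\Lag(u_r)\Big]\ .
\end{align}
Here $f$ is continuous, $f^+$ grows at most linearly, and $f^-$ grows at most quadratically.
Let
\begin{align*}
	h^p_{s,t}(x):=S_{s,t}[z\mapsto p\cdot z](x)-p\cdot x\ ,\qquad h_{s,t}:=h^0_{s,t}\ .
\end{align*}
These fields are stationary in $x$, and the height $h(t,0)$ in \eqref{e.normal} has the law of $h_{0,t}(0)$.

The operator $S_{s,t}$ is $\fil_{s,t}$-measurable, is monotone, and commutes with adding constants.
By dynamic programming, $S_{r,t}=S_{r,s}S_{s,t}$.
Being a supremum of affine functionals, $S_{s,t}f(x)$ is convex in $W$.
Suppose that $g$ is deterministic, $f$ is independent of $\fil_{s,t}$, and $x$ is $\fil_{s,t}$-measurable.
Using for $f$ a control that is nearly optimal for $g$ gives
\begin{align}
	\label{e.jensen}
	\E\big[S_{s,t}g(x)-S_{s,t}f(x)\,\big|\,\fil_{s,t}\big]\leq\sup_z\E\big[g(z)-f(z)\big]\ ,
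\end{align}
and the same holds with positive parts taken inside both expectations.
In particular, $t\mapsto\E h^p_{0,t}(0)$ is superadditive.

To have classical solutions, we replace the white noise with a spatially periodic one.
The following lemma is proven in the appendix.
\begin{lem}\label{l.period}
For every $T$, one can choose the period, and subtract from $\Ham$ a constant of size at most $C_*$, so that the following hold.
\begin{parts}
\item \label{l.period.a}
Up to a deterministic shift, $h_{0,T}(0)$ is within $L^2$ distance $1$ of its non-periodic counterpart.
\item \label{l.period.b}
For all $t$ we have $\E h_{0,t}(0)\leq0$, and $t^{-1}\E h_{0,t}(0)\to0$ as $t\to\infty$.
\item \label{l.period.c}
For all $t\leq T$ and $p\in\R^2$ we have $\E h^p_{0,t}(0)\leq\Gamma t|p|^2+1$.
\end{parts}
\end{lem}
\noindent
We work with this periodic model from now on.
No constant will depend on the period.

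Fix a slope $p$ and a horizon $T'$, and put $v(r,x):=p\cdot x+h^p_{r,T'}(x)$.
The function $h^p_{r,T'}+W(r,\cdot)$ is the classical solution of a uniformly parabolic equation on the torus with quadratic growth in the gradient \cite[Chapter~V]{LSU}.
The \textbf{characteristic} with slope $p$ and horizon $T'$ is the diffusion
$
	\d X_r=\nabla\Ham(\nabla v(r,X_r))\,\d r+\sqrt\nu\,\d B_r
$,
and it attains the supremum in \eqref{e.S}.
Write $\PP_{s,x},\EE_{s,x}$ for its law given $X_s=x$, and let
\begin{align*}
	\en^p(s,t):=h^p_{s,T'}(X_s)-h^p_{t,T'}(X_t)\ ,\qquad \en:=\en^0\ .
\end{align*}
Unless stated otherwise, the slope is $0$ and $X_0=0$.

The next lemma is our substitute for the Cole--Hopf transformation.
\begin{lem}
For all $s<t\leq T'$, $n\in(0,1]$, and $f$,
\begin{align}
	\label{e.key}
	\EE_{s,x}\exp\Big(n\big(\en^p(s,t)-p\cdot(X_t-x)+f(X_t)\big)\Big)\leq\exp\big(n\,S_{s,t}f(x)\big)\ .
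\end{align}
\end{lem}
\begin{proof}
By Jensen's inequality, it suffices to take $n=1$.
By It\^o's formula for $v+W$, the expectation in \eqref{e.S} equals
\begin{align*}
	v(s,x)+\EE\Big[f(X_t)-v(t,X_t)-\int_s^t\d r\,\big(\Lag(u_r)+\Ham(\nabla v)-u_r\cdot\nabla v\big)\Big]\ .
\end{align*}
Take $u=\nabla\Ham(\nabla v)+\sqrt\nu\,u'$.
Since $D^2\Lag\leq I$ and $\nu\leq I$, the integrand is at most $|u'_r|^2/2$.
The Bou\'e--Dupuis formula states that
\begin{align*}
	\log\EE e^{\Phi(B)}=\sup_{u'}\ \EE\Big[\Phi\Big(B+\int u'\Big)-\frac12\int|u'|^2\Big]
\end{align*}
whenever $e^{\Phi}$ and $\Phi^-$ are integrable \cite[Theorem~1.1]{HW}.
Applying it to $f(X_t)-v(t,X_t)$, viewed as a functional of the Brownian motion that drives the characteristic, gives \eqref{e.key}.
\end{proof}

\subsection{Point-to-point values}
For $N\geq1$, let
\begin{align*}
	\Xi_N:=1+\sup_{r\leq N,\,x\in\R^2}\ (1+|x|)^{-1/4}\sum_{|\alpha|\leq3}|\partial_x^\alpha W(r,x)|\ .
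\end{align*}
Standard Gaussian estimates give $\P[\Xi_N>y]\leq C_*e^{-c_*y^2/N}$.
Hence the event $\Omega:=\{\Xi_T\leq T\}$ fails with probability at most $e^{-c_*T}$.
The next two lemmas are proven in the appendix.

\begin{lem}\label{l.lip}
There exists an absolute $k_0\geq1$ such that the following holds for $N\geq C_*$.
Suppose that $1\leq s+1\leq t\leq N$, $\Xi_t\leq N$, $|y|\leq N$, $f\leq N(1+|\cdot|)$, and $S_{s,t}f(y)\geq-N$.
Then, for all $x$,
$
	S_{s,t}f(x)\geq S_{s,t}f(y)-N^{k_0}(|x-y|+|x-y|^2).
$
\end{lem}

Set $\delta:=T^{-25k_0}$ and $\sigma_0:=8\log(1/\delta)$, which is an absolute multiple of $\log T$.
Let
\begin{align*}
	\psi_\tau(z):=-|z|^2/\tau\ ,
	\qquad
	\pp(s,x;t,y):=S_{s,t}[\psi_{2\delta}(\cdot-y)](x)\ \leq\ h_{s,t}(x)\ .
\end{align*}
Write $\hat x$ for a point of $\sqrt\delta\,\Z^2$ nearest to $x$, and $Z_s$ for a point of $\Z^2$ nearest to $X_s$.

\begin{lem}\label{l.crude}
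Let $0\leq r\leq s$ and $s+1\leq t\leq T$.
\begin{parts}
\item \label{l.crude.cat}
On $\Omega$, for $|x|,|y|,|z|\leq2T^4$,
\begin{align*}
	h_{r,t}(x)&\geq\pp(r,x;s,y)+h_{s,t}(y)-1\ ,
\\
	\pp(r,x;t,z)&\geq\pp(r,x;s,y)+\pp(s,y;t,z)-1\ .
\end{align*}
The event $\Omega^{\mathrm c}$ contributes $o(1)$ to the expectation of each term, even if the points are random.
\item \label{l.crude.far}
On $\Omega$, for $|x|\leq T$, $|b|>T^4$, and $\tau\leq t$, we have $S_{0,t}[\psi_\tau(\cdot-b)](x)\leq-|b|^2/(20\Gamma t)-T$.
\item \label{l.crude.X}
For every horizon $T'\leq T$, we have $\E\sup_{r\leq T'}|X_r|\leq T^3$.
\item \label{l.crude.dec}
For the horizon $T$, with probability $1-o(1)$ uniformly in $s$ and $t$,
\begin{align*}
	|\hat X_s|,|\hat X_t|\leq T^4\ ,\quad
	\en(s,t)\leq\pp(s,\hat X_s;t,\hat X_t)+\tfrac14\sigma_0\ ,\quad
	h_{s,T}(X_s)\leq h_{s,T}(\hat X_s)+1\ .
\end{align*}
\end{parts}
\end{lem}

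Let $m(t,y):=-\E\pp(0,0;t,y)\geq0$ and $m(t):=m(t,0)$.
By Lemma~\ref{l.crude}\ref{l.crude.cat},
\begin{align}
	\label{e.msub}
	m(t+t')\leq m(t)+m(t')+2\ ,\qquad t,t'\geq1\ ,\quad t+t'\leq T\ .
\end{align}

\begin{lem}
For $t\in[1,T]$ and $y\in\R^2$,
\begin{align}
	\label{e.mean}
	\frac1{18\Gamma}\Big(m(t)+\frac{|y|^2}t\Big)-1\leq m(t,y)\leq2m(t)+\frac{|y|^2}t\ .
\end{align}
\end{lem}
\begin{proof}
Since $\psi_{2\delta}(z-y)\leq p\cdot(z-y)+\delta|p|^2/2$, Lemma~\ref{l.period}\ref{l.period.c} gives $m(t,y)\geq p\cdot y-2\Gamma t|p|^2-1$ for every $p$.
Hence $m(t,y)\geq|y|^2/(8\Gamma t)-1$.
Next, shearing the noise shows that $\pp(0,0;t,y\pm w)$ has the law of $\pp(0,0;t,y)$ computed with the Lagrangian $\Lag(\cdot\pm w/t)$.
Since $D^2\Lag\leq I$, it follows that
\begin{align*}
	m(t,y+w)+m(t,y-w)\leq2m(t,y)+|w|^2/t\ .
\end{align*}
Using this with $(y,w)$ replaced by $(0,y)$ gives the upper bound.
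Using it with $w=y$ gives $m(t)\leq2m(t,y)+|y|^2/t$, which together with the first estimate gives the lower bound.
\end{proof}

\subsection{Gaussian tools}
Let $\Phi$ be a finite, measurable, convex function of $W$.
Ehrhard's inequality \cite{Ehr}, applied to the sublevel sets of $\Phi$, says that $\Phi$ has the law of $\phi(g)$, where $g$ is a standard Gaussian and $\phi$ is convex and nondecreasing.
Write $\med\Phi:=\phi(0)$ for the median.
Convexity of $\phi$ gives
\begin{align}
	\label{e.ehr.1}
	\med\Phi\leq\E\Phi\ ,\qquad \E(\Phi-\med\Phi)^2\leq2\,\E\big((\Phi-\med\Phi)^+\big)^2\ .
\end{align}
Further, for $y>0$, $\ell\geq4$, and $\alpha\in(0,1]$,
\begin{align}
	\label{e.ehr}
	\P[\Phi>\med\Phi+y]\leq e^{-\ell}
	\quad\Longrightarrow\quad
	\P[\Phi>\med\Phi+\alpha y]\leq e^{-\alpha^2\ell/2}\ .
\end{align}
Indeed, $\P[g\geq\sqrt\ell]>e^{-\ell}$ forces $\phi(\sqrt\ell)\leq\phi(0)+y$, whence $\phi(\alpha\sqrt\ell)\leq\phi(0)+\alpha y$.

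Next, take the characteristic with horizon $T'$ and let
\begin{align*}
	\mu^-_s(z):=\P[Z_s=z\,|\,\fil_{0,s}]\ ,\qquad \mu^+_s(z):=\P[Z_s=z\,|\,\fil_{s,T'}]\ .
\end{align*}
\begin{lem}
For either sign,
\begin{align}
	\label{e.co}
	\Var h_{0,T'}(0)\geq c_*\int_0^{T'}\d s\,\E\sum_{z\in\Z^2}\mu^\pm_s(z)^2
	\geq c_*\int_0^{T'}\d s\sum_{z\in\Z^2}\P[Z_s=z]^2\ .
\end{align}
\end{lem}
\begin{proof}
By \eqref{e.S}, $h_{0,T'}(0)$ is convex and Lipschitz along Cameron--Martin directions.
Its Malliavin derivative at $(s,y)$ is therefore the subgradient given by the optimal control, namely $\EE\varphi(X_s-y)$ with $\varphi$ periodized.
Apply the Clark--Ocone formula forward or backward in time.
It expresses the variance as the time integral of $\E R(X'_s-X''_s)$, where $R$ is the spatial covariance of the noise and $X'_s,X''_s$ are independent samples from the conditional law of $X_s$.
Since $\varphi\geq0$, the function $R$ is nonnegative and is bounded below near the origin.
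Dividing unit cells into smaller ones and applying the Cauchy--Schwarz inequality give the first inequality.
The second is Jensen's inequality.
\end{proof}

Finally, the second moment method gives the following.
If $\bump_1,\ldots,\bump_N$ are independent events with a common probability $\pi\geq1/N$, then
\begin{align}
	\label{e.pz}
	E_i\subset\bump_i\ \text{ and }\ \P[E_i]\geq\alpha\pi\ \text{ for all }i
	\quad\Longrightarrow\quad
	\P[\cup_iE_i]\geq\alpha^2/2\ .
\end{align}

\section{Scales and bumps}
\label{s.scale}

\subsection{Admissible scales}
Put $\Gamma_1:=108\Gamma$ and
\begin{align*}
	H^p(t,r):=\sup_{|x|\leq r}h^p_{0,t}(x)-\Gamma_1t|p|^2\ ,
	\qquad
	G(t,\sigma,n):=\sup_{p\in\R^2}\E\exp\big(nH^p(t,\sqrt{t\sigma})\big)\ .
\end{align*}
Every $\sigma$ that we consider lies in $[\sigma_0,T]$.

Given $r>0$ and $a\in r\Z^2$, let $\square_a$ be the half-open square of side $r$ centered at $a$.
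For $a,b\in r\Z^2$, $x\in\square_a$, and $n\leq1$, we claim that
\begin{align}
	\label{e.box}
	\EE_{s,x}\Big[e^{n(\en^p(s,s+t)-\Gamma_1t|p|^2)}\,\ind_{\{X_{s+t}\in\square_b\}}\Big]
	\leq\exp\Big(n\Big(H_{a,b}-\frac{|w|^2}{8\Gamma_1t}+\frac{r^2}t\Big)\Big)\ .
\end{align}
Here $w:=b-a-2\Gamma_1tp$, and $H_{a,b}$ is the translate to $(s,a)$ of $H^q(t,r)$ for $q:=(b-a)/(2\Gamma_1t)$.
To see this, apply \eqref{e.key} with $f(z)=q\cdot z$, and note that on the event in question
\begin{align*}
	(q-p)\cdot(X_{s+t}-x)\geq2\Gamma_1t\,q\cdot(q-p)-\sqrt2\,r|q-p|\ .
\end{align*}
The resulting exponent is $n$ times $H_{a,b}-\Gamma_1t|q-p|^2+\sqrt2\,r|q-p|$, which gives \eqref{e.box}.

Take $r=\sqrt{t\sigma}$ and $n\sigma\in[\frac14,1]$.
Write $h^p_{0,kt}(x)$ as the sum of $\en^p$ over $k$ consecutive slabs, apply \eqref{e.box} in each slab, and sum over the visited cells.
The slabs are independent, and $Ck$ starting cells cover the ball of radius $\sqrt{kt\sigma}$.
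We obtain a constant $C_1=C_1(\Gamma)\geq1$ such that
\begin{align}
	\label{e.chain}
	G(kt,\sigma,n)\leq\big(C_1G(t,\sigma,n)\big)^k\ ,
	\qquad
	G(t,\sigma,n)\geq1/C_1\ .
\end{align}
The second bound follows from the first by Jensen's inequality and Lemma~\ref{l.period}\ref{l.period.b}, upon sending $k\to\infty$.
Next, for the same $n$ and for $M\geq4$, covering a ball by smaller ones and applying Jensen's inequality give
\begin{align}
	\label{e.upgrade}
	G\big(t,M\sigma,\tfrac1{M\sigma}\big)\leq\big(CM(1+G(t,\sigma,n))\big)^{4/M}\ .
\end{align}

\begin{defn}
For $t\in[1,T]$, call $(t,\sigma)$ \textbf{admissible} if $G(t',\sigma,1/\sigma)\leq2$ and $m(t')\leq\sigma$ for all $t'\in[1,t]$.
\end{defn}

We check in the appendix that $(2,\sigma_0)$ is admissible.
Let $M=M(\Gamma)$ be a large constant, to be fixed in the proof of Lemma~\ref{l.growth}.
Set $\sigma_k:=M^k\sigma_0$, and let $t_k$ be the largest $t\in\{2,3,\ldots,\lfloor T\rfloor,T\}$ such that $(t,\sigma_k)$ is admissible.
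Any interval of length in $[t_k,1000t_k]$ splits into at most $1000$ equal pieces with lengths in $[1,t_k]$.
Hence \eqref{e.msub}, \eqref{e.chain}, and \eqref{e.upgrade} show that, for $M$ large,
\begin{align}
	\label{e.tk}
	t_{k+1}\geq\min\{1000t_k,T\}\ .
\end{align}
Write $\ell_k:=\log(t_{k+1}/t_k)$.
Our goal is to show that $\ell_k$ is bounded on average.

\subsection{Consequences of admissibility}
Let $(t,\sigma)$ be admissible.
We have $\E h_{0,t}(0)^+\leq2\sigma$, so \eqref{e.mean} and \eqref{e.ehr.1} give
\begin{align}
	\label{e.L1}
	\E\,\pp(0,0;t,y)^-\leq4\sigma+|y|^2/t\ ,\qquad
	\E\,h_{0,t}(0)^-\leq4\sigma\ ,\qquad
	\Var h_{0,t}(0)\leq C\sigma^2\ .
\end{align}
Summing over unit cells gives
\begin{align}
	\label{e.sup}
	\E\exp\Big(\frac1\sigma\sup_x\big(h_{0,t}(x)-3\sigma\log(2+|x|)\big)\Big)\leq C\ .
\end{align}

\begin{lem}\label{l.disp}
Let $(T',\sigma)$ be admissible and take the horizon $T'$.
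For $1\leq s+1\leq t\leq T'$, we have $\E(h_{s,t}(X_s)^+)^2\leq C\sigma^2\log^2T$.
For $s\in[1,T'-1]$, we have $\E|X_s|\leq C\sqrt{s\sigma}\log T$.
\end{lem}
\begin{proof}
The first bound follows from \eqref{e.sup} and Lemma~\ref{l.crude}\ref{l.crude.X}.
It implies $\E\en(0,s)\geq-C\sigma\log T$.
Now sum \eqref{e.key}, with $n=1$ and $f(z)=q\cdot z$, over the four vectors $q$ of length $\sqrt{\sigma/s}$ along the axes.
Jensen's inequality gives
\begin{align*}
	\EE\,\en(0,s)+\sqrt{\sigma/(2s)}\ \EE|X_s|\leq\log4+\sum\nolimits_q h^q_{0,s}(0)^+\ .
\end{align*}
The right-hand side has mean at most $C\sigma$.
\end{proof}

On average over time, the characteristic obeys sharper bounds, which involve only the local scale.
\begin{lem}\label{l.bulk}
Let $1\leq t\leq T/10$, let $(2t,\sigma)$ be admissible, and take the horizon $T$.
Then
\begin{align*}
	\frac1T\int_t^{T-2t}\d s\ \E\Big[\en(s,s+t)^++\frac{|X_{s+t}-X_s|^2}t\Big]\leq C\sigma\ .
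\end{align*}
\end{lem}
\begin{proof}
Given $s_1\in[t,2t)$, take the partition $0=s_0<s_1<\cdots<s_k=T$ whose interior gaps equal $t$ and whose last gap lies in $[t,2t)$.
Let $r:=\sqrt{t\sigma}$, let $\square_{a_i}$ be the cell containing $X_{s_i}$, and set
\begin{align*}
	\en_i:=\en(s_{i-1},s_i)\ ,\qquad
	\sfj_i:=\frac{|a_i-a_{i-1}|^2}{64\Gamma_1t}\ ,\qquad
	\zeta_i:=(\en_i+2\sfj_i)^+-\sfj_i\ .
\end{align*}
We have $e^{\zeta_i/\sigma}\leq e^{(\en_i+\sfj_i)/\sigma}+e^{-\sfj_i/\sigma}$.
By \eqref{e.box}, a step from $\square_a$ to $\square_b$ therefore contributes at most $(e^{1+H_{a,b}/\sigma}+1)e^{-\sfj_i/\sigma}$ to $\EE_{s_{i-1},x}e^{\zeta_i/\sigma}$.
Summing over the cells and using the independence of the slabs give $\E\exp(\sum_i\zeta_i/\sigma)\leq C^k$.
Hence $\E\sum_i\zeta_i\leq Ck\sigma$.

By superadditivity, $\E\sum_i\en_i=\E h_{0,T}(0)\geq-k\sigma$.
Since $\zeta_i\geq\en_i+\sfj_i$ and $\en_i^+\leq\zeta_i+\sfj_i$, we conclude that $\E\sum_i(\en_i^++\sfj_i)\leq Ck\sigma$.
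Integrating over $s_1$ completes the proof.
\end{proof}

The next lemma says that, if $\sigma$ remains admissible for a long time, then large heights are rare at earlier times.
\begin{lem}\label{l.select}
If $(t_*,\sigma)$ is admissible and $1\leq t\leq t_*/10$, then $\P[H^0(t,\sqrt{t\sigma})>25\sigma]\leq2t/t_*$.
\end{lem}
\begin{proof}
Let $N:=\lfloor t_*/t\rfloor-2\geq t_*/(2t)$ and $t':=(N+2)t$.
For $i=1,\ldots,N$, let $x_i$ maximize $h_{it,(i+1)t}$ over the ball of radius $\sqrt{t\sigma}$, and let $\bump_i$ be the event that the maximum exceeds $25\sigma$.
By \eqref{e.jensen} and \eqref{e.L1}, the loss
\begin{align*}
	\pp(0,0;it,x_i)^-+\big(h_{it,(i+1)t}(x_i)-h_{it,t'}(x_i)\big)^+
\end{align*}
has mean at most $9\sigma$ given $\fil_{it,(i+1)t}$.
Let $E_i\subset\bump_i$ be the event that, in addition, the loss is at most $18\sigma$.
Then $\P[E_i]\geq\P[\bump_i]/2$.
On $E_i\cap\Omega$, Lemma~\ref{l.crude}\ref{l.crude.cat} gives $h_{0,t'}(0)\geq6\sigma$.
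If $\P[\bump_i]\geq1/N$, then \eqref{e.pz} gives $\P[h_{0,t'}(0)\geq6\sigma]\geq1/8-o(1)$.
This is impossible, because admissibility bounds that probability by $2e^{-6}$.
\end{proof}

\subsection{Growth of the scale produces bumps}
Fix $k$ with $t_{k+1}\leq T/1000$ and $\sigma_{k+2}\leq T$.
In this subsection, we write
\begin{align*}
	\tau:=t_k\ ,\quad \sigma:=\sigma_k\ ,\quad \sigma':=\sigma_{k+2}\ ,\quad \ell:=\ell_k\ ,\quad r:=\sqrt{\tau\sigma}\ ,
	\quad
	Y_b(t):=\sup_{|x|\leq r}S_{0,t}[\psi_\tau(\cdot-b)](x)\ .
\end{align*}
By \eqref{e.tk}, we have $\ell\geq4$, and $(1000t_{k+1},\sigma')$ is admissible.

\begin{lem}\label{l.growth}
For every $L\geq1$, there exists $D=D(L,\Gamma)$ such that, for some $t\in[\tau,2t_{k+1}]$ and $|b|\leq T^4$,
\begin{align*}
	\P\big[Y_b(t)>L(\sigma'+|b|^2/t)\big]\geq e^{-D\ell}\ .
\end{align*}
\end{lem}
\begin{proof}
Assuming the contrary, we will show that $(2t_{k+1},M\sigma)$ is admissible, which contradicts the definition of $t_{k+1}$.
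The constants $C$ in this proof do not depend on $M$, $L$, or $D$.
We write $D',D''$ for quantities that tend to infinity with $D$ when $M$ and $L$ are fixed.
Take $t\in[\tau,2t_{k+1}]$ and put $\sfd:=m(t+2\tau)/(18\Gamma)\in[0,\sigma']$.

\emph{Step 1: bounding $Y_b$.}
Let $x$ be a maximizer for the translate of $Y_b(t)$ to the slab $[\tau,\tau+t]$.
On $\Omega$,
\begin{align*}
	\pp(0,0;t+2\tau,b)\geq\pp(0,0;\tau,x)+S_{\tau,\tau+t}\big[\pp(\tau+t,\cdot\,;t+2\tau,b)\big](x)-1\ .
\end{align*}
By \eqref{e.mean} and \eqref{e.jensen}, the first two terms on the right have means at least $-3\sigma$ and $\E Y_b(t)-2\sigma$.
Applying the lower bound in \eqref{e.mean} to the left-hand side gives
\begin{align*}
	\med Y_b(t)\leq\E Y_b(t)\leq-\sfd-\frac{2|b|^2}{\Gamma_1t}+6\sigma\ .
\end{align*}
Since $Y_b(t)\geq\pp(0,0;t,b)$, the bound \eqref{e.L1} also gives $\med Y_b(t)\geq-8(\sigma'+|b|^2/t)$.
Our assumption thus allows us to apply \eqref{e.ehr} with $y=(L+8)(\sigma'+|b|^2/t)$ and $1/\alpha=(L+8)M^2\Gamma_1$.
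The result is
\begin{align}
	\label{e.Yb}
	\P\Big[Y_b(t)>-\sfd-\frac{|b|^2}{\Gamma_1t}+7\sigma\Big]\leq e^{-D'\ell}\ .
\end{align}
By Lemma~\ref{l.crude}\ref{l.crude.far} and $\ell\leq\log T$, this bound holds for $|b|>T^4$ too.

\emph{Step 2: bounding $H^p$.}
Fix $p$ and take the characteristic with slope $p$ and horizon $t$.
For $a,b\in r\Z^2$, let $w$ be as in \eqref{e.box} and set
\begin{align*}
	V_{a,b}:=\sup_{x\in\square_a}\Big(h^p_{0,t}(x)-\Gamma_1t|p|^2+\log\PP_{0,x}[X_t\in\square_b]\Big)\ .
\end{align*}
We bound the probability of $E_{a,b}:=\{V_{a,b}>-\sfd+9\sigma-|w|^2/(16\Gamma_1t)\}$ in two ways.
First, \eqref{e.key} with $n=1$ and $f=\psi_\tau(\cdot-b)$ gives
\begin{align*}
	V_{a,b}\leq Y+\sigma+p\cdot(b-a)+\sqrt2\,r|p|-\Gamma_1t|p|^2\ ,
\end{align*}
where $Y$ is a translate of $Y_{b-a}(t)$.
We have $\sqrt2\,r|p|\leq\sigma+\Gamma_1t|p|^2/6$ and
\begin{align*}
	p\cdot(b-a)\leq\frac{3|b-a|^2}{4\Gamma_1t}+\frac{\Gamma_1t|p|^2}3\ ,
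	\qquad
	\frac{|w|^2}{16\Gamma_1t}\leq\frac{|b-a|^2}{8\Gamma_1t}+\frac{\Gamma_1t|p|^2}2\ .
\end{align*}
Hence \eqref{e.Yb} gives $\P[E_{a,b}]\leq e^{-D'\ell}$.
Second, \eqref{e.box} with $n=1$ and the admissibility of $(t,\sigma')$ give $\P[E_{a,b}]\leq2\exp(1-|w|^2/(16\Gamma_1t\sigma'))$.

Take the geometric mean of the two bounds, and sum it over all $b$ and over those $a$ whose cells meet the ball of radius $\sqrt{t\sigma}$.
Since $t/\tau\leq2e^\ell$, the sum is at most $CM^2e^{2\ell-D'\ell/2}$.
If none of these events occurs, summing $e^{V_{a,b}}$ over $b$ gives $H^p(t,\sqrt{t\sigma})\leq-\sfd+9\sigma+\log(Ct)$.
As $\sigma\geq\sigma_0\geq\log(CT)$, we conclude that
\begin{align}
	\label{e.Hp}
	\P\big[H^p(t,\sqrt{t\sigma})>-\sfd+10\sigma\big]\leq e^{-D''\ell}\qquad\text{for all }p\ .
\end{align}

\emph{Step 3: bounding $G$.}
Let $\eta:=1/(4\ell)$, $n_j:=(1-\eta)^j/\sigma$, and $C_2:=e^{10}+1$.
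For $j\leq2\ell$, we have $n_j\geq1/(2\sigma)$.
We claim that, for such $j$,
\begin{align*}
	G(t,\sigma,n_j)\leq C_2\ ,\qquad 1\leq t\leq\min\{2^j\tau,2t_{k+1}\}\ .
\end{align*}
The claim holds for $j=0$ by admissibility.
In passing from $j$ to $j+1$, times $t\leq2^j\tau$ are handled by Jensen's inequality.
For the remaining $t$, \eqref{e.chain} gives $G(t,\sigma,n_j)\leq(C_1C_2)^2$.
H\"older's inequality and \eqref{e.Hp} then give
\begin{align*}
	G(t,\sigma,n_{j+1})\leq e^{10}+(C_1C_2)^2e^{-D''\ell\eta}\leq C_2
\end{align*}
for $D$ large.
Since $2^{\lfloor2\ell\rfloor}\tau\geq2t_{k+1}$, it follows that $G(t,\sigma,1/(2\sigma))\leq C_2$ on $[1,2t_{k+1}]$.

\emph{Step 4: bounding $m$.}
For $t\in[\tau,2t_{k+1}]$, combining \eqref{e.chain}, \eqref{e.Hp}, and Step~3 gives
\begin{align*}
	1/C_1\leq G\big(t,\sigma,\tfrac1{4\sigma}\big)\leq e^{(10\sigma-\sfd)/(4\sigma)}+\big(C_2e^{-D''\ell}\big)^{1/2}\ .
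\end{align*}
For $D$ large, this forces $m(t+2\tau)\leq C\sigma$.
On $[1,3\tau]$, the bound $m\leq C\sigma$ follows from \eqref{e.msub}.
By \eqref{e.upgrade}, the pair $(2t_{k+1},M\sigma)$ is therefore admissible once $M$ exceeds a constant that depends only on $\Gamma$.
We fix such an $M$.
\end{proof}

We now attach the event in Lemma~\ref{l.growth} to arbitrary nearby endpoints.
\begin{defn}
Let $A\geq1$ and $\theta\geq2$, and let $(10\theta,\sigma')$ be admissible.
Call $\bump\in\fil_{0,\theta}$ an \textbf{$\boldsymbol A$-bump at scale $\boldsymbol{(\theta,\sigma')}$} if
\begin{align*}
	\P\big[\pp(0,y;\theta,y')\geq4A\sigma'\,\big|\,\bump\big]\geq\tfrac12
	\qquad\text{for all }|y|,|y'|\leq A\sqrt{\theta\sigma'}\ .
\end{align*}
\end{defn}

\begin{prop}\label{p.bump}
For every $A\geq1$, there exists $D=D(A,\Gamma)$ such that the following holds whenever $t_{k+1}\leq T/1000$ and $\sigma_{k+2}\leq T$.
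For some $\theta\in[t_k,28t_{k+1}]$, there is an $A$-bump at scale $(\theta,\sigma_{k+2})$ with probability at least $e^{-D\ell_k}$.
\end{prop}
\begin{proof}
Take $t$ and $b$ from Lemma~\ref{l.growth}, with $L$ to be chosen, and put $\theta:=14t$.
Let $\bump$ be the event in that lemma, translated to the slab $[t,2t]$.
Condition on a realization of the noise in this slab that belongs to $\bump$.
Let $x$ be a maximizer in $Y_b$, and fix a control from $x$ that is optimal to within $1$, with endpoint $X_{2t}$.
By \eqref{e.L1} and Markov's inequality, with conditional probability at least $2/3$ we have both
\begin{align*}
	\pp(0,y;t,x)&\geq-24\sigma'-6|x-y|^2/t\ ,
\\
	\EE\,\pp(2t,X_{2t};14t,y')&\geq-24\sigma'-\frac{\EE|X_{2t}-y'|^2}{2t}
	\geq\EE\,\psi_\tau(X_{2t}-b)-24\sigma'-\frac{|b-y'|^2}t\ .
\end{align*}
When these bounds hold and $\Omega$ occurs, Lemma~\ref{l.crude}\ref{l.crude.cat} gives $\pp(0,y;\theta,y')\geq(L-CA^2)(\sigma'+|b|^2/t)$.
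Take $L=CA^2+4A$.
Since $\P[\bump]\geq T^{-D}$, we have $\P[\Omega^{\mathrm c}\,|\,\bump]=o(1)$, and the result follows.
\end{proof}

\section{Information, proof of Theorems~\ref{t.main} and \ref{t.wolf}}
\label{s.main}
Throughout this section, the characteristic has horizon $T$.
We write $F:=h_{0,T}(0)$ and $I_T:=[\sqrt T,T-\sqrt T]$.

\subsection{One window of scales}
The following proposition is the heart of the proof.

\begin{prop}\label{p.window}
There exists $A=A(\Gamma)$ and, for every $M'\geq1$, there exist $K_0<\infty$ and $\gamma>0$ depending only on $(M',\Gamma)$, such that the following holds.
Let $\bump$ be an $A$-bump at scale $(\theta,\sigma)$.
Let $(t_*,\bar\sigma)$ be admissible, with $t_*\leq\sqrt T$ and $\sigma\leq\bar\sigma\leq M'\sigma$.
Assume that
\begin{align*}
	K:=t_*/\theta\geq K_0\ ,\qquad K^{1/2}\,\P[\bump]\geq1\ .
\end{align*}
Then, for $s\in I_T$, there exist random sets $U^-_s,U^+_s\subset\Z^2$, measurable respectively with respect to $\fil_{0,s-\theta/2}$ and $\fil_{s+\theta/2,T}$, such that
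\begin{gather}
	\label{e.sparse}
	\P[z\in U^-_s\,|\,\fil_{0,s-t_*}]\leq K^{-\gamma}\ ,\qquad
	\P[z\in U^+_s\,|\,\fil_{s+t_*,T}]\leq K^{-\gamma}\qquad\text{for all }z\ ,
\\
	\label{e.hit}
	\frac1{|I_T|}\int_{I_T}\d s\ \P[Z_s\in U^-_s\cup U^+_s]\geq\frac1{500}\ .
\end{gather}
\end{prop}
\begin{proof}
Let $N:=\lceil K^{1/2}\rceil$, $\rho:=A\sqrt{\theta\sigma}$, and $R:=A\sqrt{3N\theta\bar\sigma}$.
Given a time $s$ and an index $i\in\{N+1,\ldots,3N\}$, define
\begin{align*}
	t_-:=s-i\theta\ ,\qquad s_\pm:=s\pm\theta/2\ ,\qquad t_+:=t_-+4N\theta\ .
\end{align*}
Thus $t_-<s_-<s_+<t_+$, and $t_+-t_-\leq t_*/10$ for $K_0$ large.
For $z\in\Z^2$, consider the values of the two half-paths
\begin{align*}
	\sfu^-(z)&:=\max\big\{\pp(0,0;t_-,x)+\pp(t_-,x;s_-,y)\ \big|\ |x-z|\leq R,\ |y-z|\leq\rho\big\}\ ,
\\
	\sfu^+(z)&:=\max\big\{\pp(s_+,y;t_+,x)+h_{t_+,T}(x)\ \big|\ |x-z|\leq R,\ |y-z|\leq\rho\big\}\ .
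\end{align*}
Let $\sfm^-(z)$ and $\sfm^+(z)$ be their conditional medians given $\fil_{0,t_-}$ and $\fil_{t_+,T}$, respectively, and set
\begin{align*}
	U^\pm_{s,i}:=\big\{z\ \big|\ \sfu^\pm(z)>\sfm^\pm(z)+A\sigma/2\big\}\ ,
	\qquad
	\Theta_{s,i}:=\max_{z\in\Z^2,\,|z|\leq T^4}\big(\sfm^-(z)+\sfm^+(z)\big)\ .
\end{align*}
We will take $U^\pm_s=U^\pm_{s,i}$ for a suitable $i$ that does not depend on $s$.

\emph{Step 1: the sets are sparse.}
Condition on $\fil_{0,t_-}$, and let $f$ be the maximum of $\pp(0,0;t_-,x)$ over $|x-z|\leq R$.
We have $\sfu^-(z)\leq f+\sup_{|x-z|\leq R}h_{t_-,s_-}(x)$.
Lemma~\ref{l.select} and a covering by $CA^2$ balls show that $\sfu^-(z)$ exceeds $f+25\bar\sigma$ with conditional probability at most $CA^2K^{-1/2}\leq K^{-1/3}$.
On the other hand, taking $x$ to attain $f$ and $y=z$, we see from \eqref{e.L1} that $\sfm^-(z)\geq f-CA^2\bar\sigma$.
Since $\sfu^-(z)$ is convex in the remaining noise, we may apply \eqref{e.ehr} with $1/\alpha=CAM'$.
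This gives the first bound in \eqref{e.sparse}, for every $i$.
The second bound is proven in the same way.

\emph{Step 2: the optimal value beats the medians.}
Fix $t_-\in I_T$ and let $s=t_-+i\theta$ vary with $i$, so that $t_+$ is also fixed.
Condition on $\fil_{0,t_-}\vee\fil_{t_+,T}$.
This determines the $2N$ numbers $\Theta_{s,i}$ and their maximizers $z_i$.
Call $i$ high if $\Theta_{s,i}$ is among the $N$ largest of these numbers, with ties broken by the index.

Let $\bump_i$ be the translate of $\bump$ to the slab $[s_-,s_+]$ and the center $z_i$.
These events are independent, because the slabs do not overlap.
Let $y_\pm$ be maximizing points $y$ in $\sfu^\pm(z_i)$, and set
\begin{align*}
	E_i:=\bump_i\cap\{\sfu^-(z_i)\geq\sfm^-(z_i)\}\cap\{\sfu^+(z_i)\geq\sfm^+(z_i)\}\cap\{\pp(s_-,y_-;s_+,y_+)\geq4A\sigma\}\ .
\end{align*}
The noises on $[t_-,s_-]$, $[s_-,s_+]$, and $[s_+,t_+]$ are independent, so $E_i$ has conditional probability at least $\P[\bump]/8$.
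By \eqref{e.pz}, with conditional probability at least $1/128$, the event $E_i$ occurs for some high $i$.
In that case, on $\Omega$, Lemma~\ref{l.crude}\ref{l.crude.cat} gives
\begin{align}
	\label{e.beat}
	F\geq\Theta_{s,i}+4A\sigma-4
\end{align}
for this $i$, and hence for all $N$ indices that are not high.
Now average over $t_-$ and change variables to $s$.
The probability of \eqref{e.beat}, averaged over $i$ and $s\in I_T$, is at least $1/256-o(1)$.

\emph{Step 3: one half of the characteristic is atypical.}
Consider the conditions
\begin{align*}
	\en(s_-,s_+)\leq A\sigma\ ,\qquad
	|X_{s_\pm}-X_s|\leq\rho-2\ ,\qquad
	|X_{t_\pm}-X_s|\leq R-2\ ,\qquad
	|Z_s|\leq T^4\ .
\end{align*}
Apply Lemma~\ref{l.bulk} with $\sigma$ for the lags $\theta/2$ and $\theta$, and with $\bar\sigma$ for the lags $|t_\pm-s|$.
Together with Lemma~\ref{l.crude}\ref{l.crude.X}, it shows that the conditions fail with probability at most $C/A+o(1)$, on average over $s$.
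Fix $A$ so that $C/A\leq1/1000$.
Next, write
\begin{align*}
	F=\en(0,t_-)+\en(t_-,s_-)+\en(s_-,s_+)+\en(s_+,t_+)+h_{t_+,T}(X_{t_+})\ ,
\end{align*}
and apply Lemma~\ref{l.crude}\ref{l.crude.dec} to all terms except the third.
Outside an event of probability $o(1)$, the conditions imply $F\leq\sfu^-(Z_s)+\sfu^+(Z_s)+A\sigma+\sigma$.
If also $Z_s\notin U^-_{s,i}\cup U^+_{s,i}$, then $F\leq\Theta_{s,i}+3A\sigma$, so \eqref{e.beat} fails.
Since $1/256-1/1000>1/500$, the bound \eqref{e.hit} holds on average over $i$, and hence for some $i$.
\end{proof}

\subsection{Many windows}
Fix $A$ from Proposition~\ref{p.window} and the corresponding $D$ from Proposition~\ref{p.bump}.
We need one more input, which is proven in Section~\ref{s.weak}.
\begin{prop}\label{p.weak}
For every fixed $k$, we have $t_k<T^{1/4}$ for all large enough $T$.
\end{prop}

\begin{prop}\label{p.many}
There exists $\e=\e(\Gamma)\in(0,1/(2\log M)]$ such that, with $\bar k:=\lfloor\e\log T\rfloor$, we have $t_{\bar k}<T$ for all large enough $T$.
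\end{prop}
\begin{proof}
Assume that $t_{\bar k}=T$.
We first select the windows.
Fix an integer $i\geq16D+3$, and set
\begin{align*}
	x_k:=\log\min\{t_k,\sqrt T\}\ ,\qquad \Delta_k:=x_{k+i}-x_{k+1}\ .
\end{align*}
By telescoping and Proposition~\ref{p.weak},
\begin{align*}
	\sum_{k=0}^{\bar k-1}\Delta_k=\sum_{j=1}^{i-1}\big(\tfrac12\log T-x_j\big)\geq\frac{i-1}4\log T\ .
\end{align*}
Take $K_0\geq1$ and $\gamma$ from Proposition~\ref{p.window} for $M'=M^i$.
Discard every $k$ with $\Delta_k<4D(x_{k+1}-x_k)$.
These contribute at most $2D\log T\leq\frac{i-1}8\log T$ to the sum.
Also discard every $k$ with $\Delta_k<2\log(28K_0)$.
For $\e$ small, these contribute at most $\frac{i-1}{16}\log T$.
Among the remaining indices, some residue class $\mathcal K$ modulo $i+1$ then satisfies $\sum_{k\in\mathcal K}\Delta_k\geq\frac1{32}\log T$.

For $k\in\mathcal K$, we have $t_{k+1}<\sqrt T$ and $x_{k+1}-x_k=\ell_k$.
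Take the bump at scale $(\theta_k,\sigma_{k+2})$ from Proposition~\ref{p.bump}, and put $t_{*,k}:=e^{x_{k+i}}$ and $K_k:=t_{*,k}/\theta_k$.
Then $\log K_k\geq\Delta_k-\log28\geq\Delta_k/2$, so Proposition~\ref{p.window} applies with $\bar\sigma=\sigma_{k+i}$.
Let $U^\pm_{s,k}$ be the resulting sets.
By \eqref{e.tk}, the windows are separated, in the sense that $t_{*,k}\leq\theta_{k'}/2$ for $k<k'$ in $\mathcal K$.

We now bound the entropy.
Put $\hat\sigma:=\sigma_{\bar k}$ and $\hat R:=\sqrt{T\hat\sigma}\log T$, and let $\omega_0$ be the probability distribution on $\Z^2$ proportional to $e^{-|z|/\hat R}$.
Define
\begin{align*}
	\omega^\pm_s(z):=\omega_0(z)\prod_{k\in\mathcal K}\tfrac12\big(1+K_k^{\gamma}\,\ind_{\{z\in U^\pm_{s,k}\}}\big)\ .
\end{align*}
Applying \eqref{e.sparse} to the factors one by one, in increasing order of $k$, gives $\E\sum_z\omega^\pm_s(z)\leq1$.
The function $\omega^\pm_s$ is measurable with respect to the sigma algebra that defines $\mu^\pm_s$.
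Hence $\E[\omega^\pm_s(Z_s)/\mu^\pm_s(Z_s)]\leq1$.
Using Jensen's inequality twice, and then Lemma~\ref{l.disp}, we obtain
\begin{align*}
	\log\E\sum_z\mu^\pm_s(z)^2
	&=\log\E\,\mu^\pm_s(Z_s)
	\geq\E\log\mu^\pm_s(Z_s)
	\geq\E\log\omega^\pm_s(Z_s)
\\
	&\geq-2\log\hat R-C-\e\log T+\gamma\sum_{k\in\mathcal K}\P[Z_s\in U^\pm_{s,k}]\,\log K_k\ .
\end{align*}
By \eqref{e.hit}, the average of the last term over $s\in I_T$ and over the two signs is at least $\gamma'\log T$, where $\gamma':=\gamma/64000$ does not depend on $\e$.
Inserting this into \eqref{e.co} and comparing with \eqref{e.L1} give
\begin{align*}
	C\hat\sigma^2\geq\Var F\geq c_*\,\frac T{\hat R^2}\,T^{\gamma'-\e}=c_*\,\frac{T^{\gamma'-\e}}{\hat\sigma\log^2T}\ .
\end{align*}
Since $\hat\sigma\leq\sigma_0T^{\e\log M}$, this is false for large $T$ once $\e(1+3\log M)<\gamma'$.
\end{proof}

\subsection{Completing the proof}
By Proposition~\ref{p.many}, there exists $k\in[\bar k/2,\bar k-2]$ with $\ell_k\leq3/\e$.
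For this $k$, we have $t_{k+1}\leq T/1000$ and $T^{\e/2}\leq\sigma:=\sigma_{k+2}\leq T$.
Proposition~\ref{p.bump} gives an $A$-bump at a scale $(\theta,\sigma)$, with probability at least $\pi:=e^{-3D/\e}$.
Note that $\pi$ depends only on $\Gamma$.

By Lemmas~\ref{l.bulk} and \ref{l.crude}\ref{l.crude.dec} and our choice of $A$, there exists $s\in[\theta,T-2\theta]$ such that, with probability at least $9/10$,
\begin{gather*}
	|\hat X_s|,|\hat X_{s+\theta}|\leq T^4\ ,\qquad |\hat X_{s+\theta}-\hat X_s|\leq A\sqrt{\theta\sigma}\ ,
\\
	F\leq\pp(0,0;s,\hat X_s)+h_{s+\theta,T}(\hat X_{s+\theta})+A\sigma+\sigma/2\ .
\end{gather*}
Resample the noise on $[s,s+\theta]$ independently of everything, and let $\widetilde F$ be the resulting value.
Conditionally on the original noise and on $X$, the new point-to-point value from $(s,\hat X_s)$ to $(s+\theta,\hat X_{s+\theta})$ is at least $4A\sigma$ with probability at least $\pi/2$.
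Lemma~\ref{l.crude}\ref{l.crude.cat}, applied to the resampled noise, then gives
\begin{align*}
	\P[\widetilde F-F\geq2\sigma]\geq\tfrac9{20}\pi-o(1)\geq\pi/4\ .
\end{align*}
Since $F$ and $\widetilde F$ have the same law, $\P[|F-y|\geq T^{\e/2}]\geq\pi/8$ for every $y\in\R$.
By Lemma~\ref{l.period}\ref{l.period.a}, this proves \eqref{e.main} for \eqref{e.normal}, with $\kappa=\min\{\e/4,\pi/10\}$.
As explained in Section~\ref{s.tools.norm}, Theorems~\ref{t.main} and \ref{t.wolf} follow.
\qed

\section{Leaving weak coupling, proof of Proposition~\ref{p.weak}}
\label{s.weak}
Fix $k$ and write $\Lambda:=\log T$, $\sigma:=\sigma_k$, $t_*:=T^{1/4}$, and $\tau:=T^{1/16}$.
Thus $\sigma$ is a fixed multiple of $\Lambda$, and we allow $c_*,C_*$ to depend on $k$.
Assume that $(t_*,\sigma)$ is admissible.
We will derive incompatible upper and lower bounds on $\Var h_{0,\tau}(0)$.
By Lemma~\ref{l.select},
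\begin{align}
	\label{e.weak.select}
	\P[h_{0,t}(0)>25\sigma]\leq T^{-1/6}\ ,\qquad1\leq t\leq31\sigma\tau\ .
\end{align}

\subsection{An exponential tail with a fixed rate}
We first show that
\begin{align}
	\label{e.weak.tail}
	\P[h_{0,t}(0)>y]\leq e^{-c_*y}\ ,\qquad t\in[1,\tau]\ ,\quad y\in[1,\sigma]\ .
\end{align}
Let $N:=\lceil30\sigma/y\rceil$ and $\pi:=\P[h_{0,t}(0)>y]^N$.
Consider the path that, on each slab $[(i-1)t,it]$, follows the characteristic with horizon $it$.
By stationarity and the independence of the slabs, the variables $\eta_i:=h_{(i-1)t,it}(X_{(i-1)t})$ are independent copies of $h_{0,t}(0)$ under $\P$.
Iterating \eqref{e.key} gives
\begin{align*}
	h_{0,Nt}(0)\geq\log\EE\,e^{\eta_1+\cdots+\eta_N}\geq30\sigma+\log\PP[\eta_1,\ldots,\eta_N>y]\ .
\end{align*}
The last probability has mean $\pi$, so it is at least $\pi/2$ with probability at least $\pi/2$.
By \eqref{e.weak.select}, this forces $\pi/2\leq T^{-1/6}$, which gives \eqref{e.weak.tail}.

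Next, for $t\in[2,\tau]$ and $y\geq-2$, we claim that
\begin{align}
	\label{e.weak.cell}
	\P\Big[\sup_{|x|\leq1}h_{0,t}(x)>y\Big]\leq\Lambda^{C}\,\P[h_{0,t}(0)>y-1]+T^{-1}\ .
\end{align}
Write $h_{0,t}=S_{0,1}h_{1,t}$.
By \eqref{e.sup}, outside an event of probability $T^{-1}$, we have $\Xi_1\leq\Lambda^3$ and $h_{1,t}\leq\Lambda^3(1+|\cdot|)$.
If the supremum exceeds $y$, Lemma~\ref{l.lip} with $N=\Lambda^3$ then shows that $h_{0,t}>y-1$ on a subset of $\{|x|\leq2\}$ with area at least $\Lambda^{-C}$.
Applying Markov's inequality to this area gives \eqref{e.weak.cell}.

\subsection{The characteristic avoids sparse sets}
Take a horizon $T'\leq t_*$.
Let $U_s\subset\Z^2$ be $\fil_{s,T'}$-measurable sets with $\P[z\in U_s]\leq\exp(-\Lambda^{1/20})$ for all $s$ and $z$.
We claim that
\begin{align}
	\label{e.weak.avoid}
	\int_1^{T'-1}\frac{\d s}s\ \P[Z_s\in U_s]^2\leq\Lambda^{-10}\ .
\end{align}
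By Lemma~\ref{l.disp}, $\P[|Z_s|>\sqrt s\,\Lambda^{10}]\leq C_*\Lambda^{-8}$.
Applying the Cauchy--Schwarz inequality to the remaining sites gives
\begin{align*}
	\P[Z_s\in U_s]^2\leq C_*\Lambda^{-16}+Cs\,\Lambda^{20}\exp(-\Lambda^{1/20})\ \E\sum_z\mu^+_s(z)^2\ .
\end{align*}
Divide by $s$, integrate, and use \eqref{e.co} and \eqref{e.L1}.
This gives \eqref{e.weak.avoid}.

\subsection{An upper bound on the variance}
We show that
\begin{align}
	\label{e.weak.med}
	\med h_{0,\tau}(0)\geq-\Lambda^{1/10}\ .
\end{align}
Suppose not.
Then \eqref{e.weak.tail} with $y=\Lambda^{1/10}$ and \eqref{e.ehr} with $\alpha=1/4$ give $\P[h_{0,\tau}(0)>-3]\leq\exp(-c_*\Lambda^{1/10})$.
Take the horizon $t_*$.
By \eqref{e.weak.cell}, the bound \eqref{e.weak.avoid} applies to
\begin{align*}
	U_s:=\Big\{z\ \Big|\ \sup_{|x-z|\leq1}h_{s,s+\tau}(x)>-2\Big\}\ ,\qquad s\in[\tau,t_*-2\tau]\ ,
\end{align*}
with $U_s:=\emptyset$ for other $s$.

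On the other hand, \eqref{e.key} with $f=0$ gives $\EE\,\en(s,t)\leq\EE\,h_{s,t}(X_s)$.
Sum this over a partition of $[0,t_*]$ with interior gaps $\tau$, as in the proof of Lemma~\ref{l.bulk}.
The left-hand sides add up to $h_{0,t_*}(0)$, whose mean is at least $-\sigma$.
By Lemma~\ref{l.disp}, the first and last terms on the right have means at most $C_*\Lambda^2$.
Averaging over the offset of the partition, we see that $\zeta_s:=h_{s,s+\tau}(X_s)$ has mean at least $-1$ on average over $s\in[\tau,t_*-2\tau]$.
Lemma~\ref{l.disp} also gives $\E((\zeta_s+2)^+)^2\leq C_*\Lambda^4$.
By the Cauchy--Schwarz inequality, the average of $\P[\zeta_s>-2]$ is therefore at least $c_*\Lambda^{-4}$.
Since $\zeta_s>-2$ implies $Z_s\in U_s$, the integral in \eqref{e.weak.avoid} is at least $c_*\Lambda^{-8}$.
This contradiction proves \eqref{e.weak.med}.

By \eqref{e.weak.tail} and admissibility, $\E(h_{0,\tau}(0)^+)^2\leq C_*$.
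Hence \eqref{e.ehr.1} and \eqref{e.weak.med} give
\begin{align}
	\label{e.weak.var}
	\E\,h_{0,\tau}(0)^2\leq C_*\Lambda^{1/5}\ .
\end{align}

\subsection{A lower bound on the variance}
Now take the horizon $\tau$ and $s\in[1,\tau-2]$.
By \eqref{e.weak.tail} and \eqref{e.weak.cell}, the bound \eqref{e.weak.avoid} applies to the sets $\{z\,|\,\sup_{|x-z|\leq1}h_{s,\tau}(x)>\Lambda^{1/2}\}$.
Combining this with \eqref{e.weak.var} shows that, for all $s$ outside a set of $(\d s/s)$-measure at most $1$,
\begin{align}
	\label{e.weak.en}
	\P[\en(0,s)\geq-2\Lambda^{1/2}]=1-o(1)\ .
\end{align}
Fix such an $s$.
We use \eqref{e.weak.en} to improve the bound on $X_s$ in Lemma~\ref{l.disp}.

Consider the $b\in\sqrt s\,\Z^2$ with $\Lambda^{3/4}\leq|b|^2/s\leq\Lambda^5$, and let $\Phi_b:=S_{0,s}[\psi_s(\cdot-b)](0)\leq h_{0,s}(0)$.
Since $\psi_s(z-b)\leq q\cdot(z-b)+s|q|^2/4$ for every $q$, Lemma~\ref{l.period}\ref{l.period.c} gives
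\begin{align*}
	\med\Phi_b\leq\E\Phi_b\leq1-\frac{|b|^2}{5\Gamma s}\leq-\frac{\Lambda^{3/4}}{6\Gamma}\ .
\end{align*}
Apply \eqref{e.ehr} to \eqref{e.weak.select}, with $y=25\sigma-\med\Phi_b$ and $\alpha y=-\frac12\med\Phi_b$, so that $\alpha\geq c_*\Lambda^{-1/4}$.
The result is $\P[\Phi_b>-\Lambda^{3/4}/(12\Gamma)]\leq\exp(-c_*\Lambda^{1/2})$.
With cells of side $\sqrt s$, \eqref{e.key} gives
\begin{align*}
	\PP\big[X_s\in\square_b,\ \en(0,s)\geq-2\Lambda^{1/2}\big]\leq\exp\big(\Phi_b+1+2\Lambda^{1/2}\big)\ .
\end{align*}
Sum over the at most $C\Lambda^5$ values of $b$, and use \eqref{e.weak.en}.
More distant cells are visited with probability $o(1)$ by Lemma~\ref{l.disp}.
We conclude that $|X_s|\leq2\sqrt s\,\Lambda^{3/8}$ with probability $1-o(1)$.

It follows that $\sum_z\P[Z_s=z]^2\geq c/(s\Lambda^{3/4})$.
Integrating over $s$ in \eqref{e.co} gives $\Var h_{0,\tau}(0)\geq c_*\Lambda^{1/4}$.
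This contradicts \eqref{e.weak.var} for large $T$ and proves Proposition~\ref{p.weak}.
\qed

\appendix
\section{}
We start with a bound on the payoff that holds with or without periodization.
Take a control on $[s,t]\subset[0,N]$ started from $x$, where $N\geq1$.
Put $J:=\EE\int|u|^2$ and $V:=N+|x|+\int|u|+\sup_r|B_r-B_s|$.
Then $|\act_{s,t}|\leq C_*\Xi_NV^{5/4}$ and $\EE V^2\leq C((N+|x|)^2+NJ)$.
Also, $|u|^2/(3\Gamma)-C_*\leq\Lag(u)\leq|u|^2+C_*$.
By Young's inequality,
\begin{align}
	\label{e.payoff}
	-2J-C_*\Xi_N^3(N+|x|)^2\leq\EE\Big[\act_{s,t}-\int_s^t\Lag(u)\Big]\leq-\frac J{4\Gamma}+C_*\Xi_N^3(N+|x|)^2\ .
\end{align}

\begin{proof}[Proof of Lemma~\ref{l.period}]
Periodize the white noise from a centered square of side $\Pi$.
For $\Pi$ large, the periodic and non-periodic fields $W$ agree on $\{|x|\leq\Pi/4\}$.
Fix $N$ and take $t,|p|\leq N$.
Let $\Xi$ be the sum of $\Xi_N$ over the two fields.
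By \eqref{e.payoff}, in both problems we may restrict to controls with $J\leq C_*(N)\,\Xi^3$.
For such controls, the two payoffs differ by at most
\begin{align*}
	C_*\,\Xi\ \EE\big[V^{5/4}\ind_{\{V\geq\Pi/4\}}\big]\leq C_*(N)\,\Xi^4\,\Pi^{-3/4}\ .
\end{align*}
Hence $h^p_{0,t}(0)$ converges in $L^2$ as $\Pi\to\infty$, locally uniformly in $(t,p)$.

Next, uniformly in $\Pi$,
\begin{align}
	\label{e.quadgrowth}
	\E h^p_{0,t}(0)\leq t\big(\tfrac34\Gamma|p|^2+C_*\big)\ .
\end{align}
Indeed, by comparison we may replace $\Ham(q)$ with $\frac34\Gamma|q|^2+C_*$, and a shear then reduces the claim to $p=0$.
For $n$ so large that $n\nu\geq\frac32\Gamma I$, It\^o's formula shows that $e^{-C_*t}\int\d x\,e^{nh(t,x)}$ is a supermartingale on the torus.
Jensen's inequality gives \eqref{e.quadgrowth}.

Let $\lambda_\Pi:=\sup_tt^{-1}\E h_{0,t}(0)\in[\Ham(0),C_*]$ for the periodic model.
This is the constant that we subtract from $\Ham$.
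Part~\ref{l.period.b} follows from superadditivity, and Part~\ref{l.period.a} follows from the convergence above.
The convergence also gives $\liminf_{\Pi\to\infty}\lambda_\Pi\geq\Heff(0)$.
In the non-periodic model, $\E h^p_{0,t}(0)\leq t\Heff(p)\leq t(\Heff(0)+\Gamma|p|^2)$.
These facts give Part~\ref{l.period.c} for $p$ in any fixed ball, once $\Pi$ is large.
For large $|p|$, Part~\ref{l.period.c} follows from \eqref{e.quadgrowth}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.lip}]
By \eqref{e.payoff} and the hypotheses, a nearly optimal control $u$ from $y$ has $J$ bounded by an absolute power of $N$.
Starting from $x$, use the control $u+(y-x)\ind_{[s,s+1]}$.
The two trajectories stay within distance $|x-y|$ and agree after time $s+1$.
The payoffs therefore differ by at most
\begin{align*}
	C_*\,\Xi_t\,|x-y|\ \EE\big[(V+|x-y|)^{1/4}\,V\big]+\tfrac12|x-y|^2\ ,
\end{align*}
where $V$ refers to $u$.
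This has the required form.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.crude}]
Starting from $(s,y)$, the feedback control $u_r=(z-X_r)/(t-r+\delta)$ satisfies
\begin{align}
	\label{e.bridge}
	J\leq|y-z|^2+2\log\big((t-s+\delta)/\delta\big)\ ,\qquad \EE\,\psi_{2\delta}(X_t-z)\geq-1-\delta|y-z|^2\ .
\end{align}
By \eqref{e.payoff}, on $\Omega$ we have $h_{s,t}(y)\geq\pp(s,y;t,z)\geq-T^{12}$ for $|y|,|z|\leq2T^4$.
Apply Lemma~\ref{l.lip} with $N=T^{12}$.
For $g=h_{s,t}$ and for $g=\pp(s,\cdot\,;t,z)$, it gives
\begin{align}
	\label{e.pin}
	g\geq g(y)+\psi_{2\delta}(\cdot-y)-1\ ,\qquad g(\hat y)\geq g(y)-1\ .
\end{align}
Applying $S_{r,s}$ to the first bound gives the inequalities in Part~\ref{l.crude.cat}.
Off $\Omega$, all terms are bounded in absolute value by a polynomial in $(T,\Xi_T)$, which gives the last claim in that part.

For Part~\ref{l.crude.far}, put $z:=\EE X_t$.
We have $J\geq|z-x|^2/t$ and $\EE\psi_\tau(X_t-b)\leq-|z-b|^2/t$.
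By \eqref{e.payoff}, on $\Omega$ the payoff is at most $-|b-x|^2/(5\Gamma t)+C_*T^5$.
This suffices, because $|b|^2/t\geq T^7$.

For Part~\ref{l.crude.X}, comparing the optimal control with $u=0$ in \eqref{e.payoff} gives $J\leq C_*\Xi_T^3T^2$.
Hence $\E\sup|X|\leq\E\sqrt{TJ}+C\sqrt T\leq C_*T^{9/4}$.

For Part~\ref{l.crude.dec}, apply \eqref{e.key} with $f=\psi_{2\delta}(\cdot-y)$ to get
\begin{align*}
	\EE_{s,x}\big[e^{\en(s,t)-\pp(s,x;t,y)}\,\ind_{\{\hat X_t=y\}}\big]\leq e\ .
\end{align*}
Sum over the at most $CT^8/\delta$ points $y\in\sqrt\delta\,\Z^2$ with $|y|\leq T^4$, and apply Markov's inequality.
Together with Part~\ref{l.crude.X}, this gives $\en(s,t)\leq\pp(s,X_s;t,\hat X_t)+\log(T^9/\delta)$ with probability $1-o(1)$.
The second bound in \eqref{e.pin} lets us replace $X_s$ with $\hat X_s$, and it also gives the claim on $h_{s,T}$.
\end{proof}

\begin{proof}[Proof that $(2,\sigma_0)$ is admissible]
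Take $t\in[1,2]$.
The control in \eqref{e.bridge} does not depend on the noise, so $m(t)\leq C_*+2\log(3/\delta)\leq\sigma_0$.
Next, $p\cdot\EE\int u-J/(4\Gamma)\leq\Gamma t|p|^2$, so \eqref{e.payoff} gives $\E H^p(t,1)\leq C_*$ for all $p$.
By \eqref{e.S}, $H^p(t,1)$ is $C_*$-Lipschitz along Cameron--Martin directions.
Gaussian concentration then gives $\E e^{H^p(t,1)}\leq C_*$.
Covering by unit balls and applying Jensen's inequality, we conclude that $G(t,\sigma_0,1/\sigma_0)\leq(C_*\sigma_0)^{1/\sigma_0}\leq2$.
\end{proof}

\end{document}
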